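\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\bC{\mathbb C}\def\bZ{\mathbb Z}\def\bN{\mathbb N}\def\bR{\mathbb R}
\def\bH{\mathbb H}\def\bT{\mathbb T}\def\bD{\mathbb D}
\def\HH{\mathbf H}\def\PP{\mathbf P}\def\ii{\mathbf i}
\def\sX{\mathscr X}
\def\cC{\mathcal C}\def\cM{\mathcal M}\def\cP{\mathcal P}\def\cK{\mathcal K}
\def\cQ{\mathcal Q}\def\cO{\mathcal O}\def\cI{\mathcal I}
\def\gr{\operatorname{gr}}\def\supp{\operatorname{supp}}
\def\Sym{\operatorname{Sym}}\def\Spec{\operatorname{Spec}}

\title{Contact loci and nearby cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

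\begin{document}

\begin{abstract}
Budur, Fern\'andez de Bobadilla, L\^e and Nguyen found a spectral sequence for the cohomology of the $m$-th contact locus of a regular function, for $m>0$. We assemble these spectral sequences into a single one, of finitely generated modules over a polynomial ring, and we continue the abutment to all $m\in\bZ$. The continuation is the nearby cycle complex at $m=0$, and it satisfies Verdier duality between $m$ and $-m$. Thus a spectral sequence whose second page is defined by the contact loci alone converges to the integral cohomology of the Milnor fiber, compatibly with the monodromy. As an application, a Jordan block of size $k$ forces the Betti numbers of the contact loci to grow at least like $m^{k-1}$.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper starts from the main theorem of \cite{BFLN}, which answered a question of McLean \cite{Mc}. Given a regular function $f$, an integer $m>0$ and an $m$-separating log resolution, that theorem provides a spectral sequence for the compactly supported cohomology of the $m$-th contact locus of $f$. For suitable resolutions the spectral sequence degenerates in the case of hyperplane arrangements \cite{BT} and of semihomogeneous singularities \cite{LH}, and the contact loci of plane curves are described in \cite{BL}. In general, the theorem treats one $m$ at a time, on a resolution that depends on $m$.

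In Grothendieck groups, the different values of $m$ are closely related. Denef and Loeser \cite{DL98,DL02} showed that the classes of the contact loci have a rational generating series, and that its value at infinity gives the class of the nearby cycles. Bittner \cite{Bi} proved a functional equation for this series. Such identities do not see individual cohomology groups, torsion, or the unipotent part of the monodromy. We strengthen the theorem of \cite{BFLN} so as to obtain counterparts of all three facts for complexes of sheaves, with integral coefficients and with no assumption on the singularities.

Let $X$ be a smooth complex variety of dimension $d$, let $f$ be a non-zero, non-invertible regular function on it, and let $\Sigma$ be a Zariski closed subset of $X_0=f^{-1}(0)$. For $m>0$ put
$$
\sX_m(f,\Sigma)=\{\gamma:\Spec\bC[t]/(t^{m+1})\to X\mid \gamma(0)\in\Sigma,\ f(\gamma)=t^m\}.
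$$
Write $\sX_m=\sX_m(f,X_0)$, and let $\pi_0:\sX_m\to X_0$ send a jet to its center. The coefficient ring $\Lambda$ is $\bZ$ or a field. We denote dualizing complexes by $\omega$ and Verdier duality by $\bD$. Define complexes on $X_0$ by
$$
\Psi_m=R\pi_{0*}\,\omega_{\sX_m}[2-2d(m+1)],\qquad
\Psi_0=\psi_f\Lambda,\qquad
\Psi_{-m}=R\pi_{0!}\,\Lambda_{\sX_m}[2dm],
$$
where $m>0$ and $\psi_f\Lambda$ is the nearby cycle complex. The monodromy $T$ acts on $\Psi_0$. It acts on $\Psi_m$ through the rotation of the parameter $t$ by the angle $2\pi/m$.

Let $\bH^*$ stand for either of the functors $H^*_\Sigma(X_0,-)$ and $H^*_c(\Sigma,-)$. For $m>0$,
$$
H^q_\Sigma(X_0,\Psi_m)=H^{BM}_{2d(m+1)-2-q}(\sX_m(f,\Sigma)),\qquad
H^q_c(\Sigma,\Psi_{-m})=H_c^{q+2dm}(\sX_m(f,\Sigma)).
$$
If $\Sigma=\{x\}$, the two functors take $\Psi_0$ to $H_{2d-2-*}(F_x)$ and $H^*(F_x)$, where $F_x$ is the Milnor fiber. Set
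$$
\HH=\bigoplus_{m>0}\bH^*(\Psi_m).
$$

Let $\Theta$ be a closed subvariety of the locus of jets along which $f$ has order $b>0$, and let $c$ be its codimension in the jet scheme. Placing a jet from $\Theta$ at a point $a>0$ of the $t$-line, and letting $a$ tend to $0$, defines a \emph{fusion operator}
$$
[\Theta]:\Psi_m\to\Psi_{m+b}[2c]\qquad(m\ge0).
$$
The construction is in Section \ref{secProof}. These operators commute with each other and with $T$. Let $R$ be the $\Lambda$-algebra of endomorphisms of $\HH$ that they generate, graded by $b$, and let $\PP=\operatorname{Proj}R$. The shifted module $\HH(m)$ defines a sheaf $\widetilde{\HH(m)}$ on $\PP$. Its cohomology has a further grading, written as a superscript, which comes from the degree in $\bH^*$. None of these objects involves a resolution.

Now let $h:Y\to X$ be a log resolution of $f$, obtained by blowing up smooth centers over $X_0$. We impose no separation condition and no condition on $h^{-1}(\Sigma)$. Let $E_i$, $i\in S$, be the components of $E=h^{-1}(X_0)$, and write
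$$
\operatorname{div}(f\circ h)=\sum N_iE_i,\qquad K_{Y/X}=\sum(\nu_i-1)E_i.
$$
Choose an $h$-very ample divisor $W=-\sum w_iE_i$ with $w_i\ge0$. For $\lambda\in\bZ^S$ put $N(\lambda)=\sum N_i\lambda_i$, and define $\nu(\lambda)$ and $w(\lambda)$ likewise. For $I\subset S$ let $e_I=\sum_{i\in I}e_i\in\bN^S$ be the indicator vector, $N_I=N(e_I)$ and $\nu_I=\nu(e_I)$.

For $I\neq\emptyset$ let $E_I^\circ=\bigcap_{i\in I}E_i\setminus\bigcup_{i\notin I}E_i$. The leading term of $f\circ h$ is a function on the normal bundle of $E_I^\circ$. Let $G_I$ be the locus where it equals $1$. This is smooth of dimension $d-1$, with a projection $\varpi:G_I\to E_I^\circ\subset Y$. Put $G_\lambda=G_{\supp\lambda}$, and let $G_{\lambda,\Sigma}$ be its part over $\Sigma$. Finally, let $\Theta_i$ be the closure, among the jets with contact order $N_i$, of the set of jets that lift to jets transverse to $E_i^\circ$. Put
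$$
\theta_i=[\Theta_i]:\Psi_m\to\Psi_{m+N_i}[2\nu_i],\qquad \Lambda[\theta]=\Lambda[\theta_i\mid i\in S].
$$

\begin{theorem}\label{main}
With $f$, $\Sigma$, $h$ and $W$ as above, the following hold.

{\rm (i)} For every $m>0$ the complex $\Psi_m$ has a finite filtration with
$$
\gr^p\Psi_m\simeq\bigoplus_{\lambda\in\bN^S,\ N(\lambda)=m,\ w(\lambda)=p}R(h\varpi)_*\Lambda_{G_\lambda}[-2\nu(\lambda)].
$$
It defines a spectral sequence $E_r(m)\Rightarrow\bH^*(\Psi_m)$. The dual filtration defines a spectral sequence
\begin{equation}\label{eqSS}
E_1^{p,q}=\bigoplus_{N(\lambda)=m,\ w(\lambda)=-p}H_c^{p+q-2(dm-\nu(\lambda))}(G_{\lambda,\Sigma})\quad\Rightarrow\quad H_c^{p+q}(\sX_m(f,\Sigma)).
\end{equation}

{\rm (ii)} The sum $\bigoplus_{m>0}E_r(m)\Rightarrow\HH$ is a spectral sequence of finitely generated $\Lambda[\theta]$-modules. All the $E_r(m)$ degenerate at a page independent of $m$. They all degenerate at $E_1$ as soon as this happens for the finitely many values $m=N_I$ with $E_I^\circ\ne\emptyset$.

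{\rm (iii)} The scheme $\PP$ is projective over $\Lambda$, and the sheaves $\widetilde{\HH(m)}$ are coherent. For every $m\in\bZ$ there is a spectral sequence
$$
E_2^{p,q}=H^p\big(\PP,\widetilde{\HH(m)}\big)^q\quad\Rightarrow\quad \bH^{p+q}(\Psi_m),
$$
which is $T$-equivariant for $m\geq 0$. In particular, for $m=0$ and $\Sigma=\{x\}$ it converges to the homology, respectively the cohomology, of the Milnor fiber $F_x$.
\end{theorem}

Suppose that $h$ is $m$-separating and that $h^{-1}(\Sigma)$ is a divisor. Then only multiples of the $e_i$ contribute to \eqref{eqSS}, and $G_{\{i\}}$ is the cyclic cover $\tilde E_i^\circ$ of \cite{BFLN}. Poincar\'e duality on $\tilde E_i^\circ$ turns \eqref{eqSS} into \cite[Theorem 1.1]{BFLN}.

The main point is (iii). It comes with a recurrence for the complexes $\Psi_m$, valid on the whole of $\bZ$.

\begin{theorem}\label{cube}
For every $m\in\bZ$ there is a commutative cube of complexes of sheaves on $X_0$, indexed by the subsets $L\subset S$, whose vertex $L$ is quasi-isomorphic to $\Psi_{m+N_L}[2\nu_L]$ and whose total complex
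$$
\Psi_m\to\bigoplus_{|L|=1}\Psi_{m+N_L}[2\nu_L]\to\bigoplus_{|L|=2}\Psi_{m+N_L}[2\nu_L]\to\cdots\to\Psi_{m+N_S}[2\nu_S]
$$
is acyclic. For $m\ge0$ the edges are the operators $\theta_i$. The case $m=-N_S$ yields a spectral sequence
\begin{equation}\label{eqMil}
E_1^{-p,q}=\bigoplus_{L\subset S,\ |L|=p+1}H_c^{q+2(dN_L-\nu_L)}(\sX_{N_L}(f,\Sigma))\quad\Rightarrow\quad H_c^{q-p}(\Sigma,\psi_f\Lambda)\qquad(p\ge 0).
\end{equation}
\end{theorem}

Theorem \ref{main} limits the amount of cancellation that can take place in \eqref{eqSS}.

\begin{corollary}\label{jordan}
Let $x\in X_0$ and $n_0=\operatorname{lcm}(N_i\mid i\in S)$. If the monodromy on $H^*(F_x,\bC)$ has a Jordan block of size $k$ with eigenvalue $\zeta$, then the $\zeta$-eigenspaces of $T$ satisfy
$$
\liminf_{j\to\infty}\frac{\dim H_c^*(\sX_{jn_0}(f,x),\bC)_\zeta}{j^{k-1}}\ \ge\ \frac1{(k-1)!}.
$$
\end{corollary}

The first page of \eqref{eqSS} has rank $O(m^{d-1})$, so the corollary refines the bound $k\le d$ of the monodromy theorem. In particular the exponent is attained whenever $k=d$, as in the examples of \cite{Ma}.

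\begin{example}
(i) Let $f=x^r$ on $\bC$. Theorem \ref{cube} says that $\Psi_m\simeq\Psi_{m+r}[2]$ for all $m\in\bZ$. For $m=0$ this matches the $r$ points of the Milnor fiber with the $r$ components of $\sX_r$. Equality holds in Corollary \ref{jordan}.

(ii) Let $f$ be homogeneous of degree $r\ge2$ on $\bC^d$, $d\ge3$, with an isolated singularity, and let $\Sigma=\{0\}$. One blowup resolves $f$, with $(N_i,\nu_i)=(r,d)$ and $(1,1)$. Since $\sX_1(f,0)$ is empty, \eqref{eqMil} is a long exact sequence
$$
\cdots\to H_c^{q+2dr-2}(\sX_{r+1}(f,0))\to H_c^{q+2d(r-1)}(\sX_r(f,0))\to H^q(F_0)\to\cdots.
$$
Here $\sX_r(f,0)=F_0\times\bC^{d(r-1)}$, and $\sX_{r+1}(f,0)$ is an affine bundle of rank $dr-1$ over $X_0\setminus\{0\}$. The first two terms are therefore $H^{q-1}(\partial F_0)$ and $H^q(F_0,\partial F_0)$, as in the sequence of the pair $(F_0,\partial F_0)$.
\end{example}

\begin{rem}
The filtration in (i) is the one of \cite{BFLN}. The fusion operators come from the factorization structure of jet spaces, for which see \cite{KV}. Budur \cite{Bu} has recently used collisions of formal loops to define a product on the loop cohomology of a smooth affine variety, together with a multiplicative spectral sequence. Two ideas behind (ii) appear there: closures of contact strata give permanent cycles, and the first page is generated by contact vectors with entries $0$ and $1$. The symplectic models are \cite{GP,Po}. Thus (i) and (ii) are counterparts, for contact loci, of those results. The use of a \v Cech complex to continue a Hilbert function to negative degrees is classical for Stanley--Reisner rings \cite{St}, and a related idea occurs in Rabinowitz Floer theory \cite{GGV}. What is new in (iii) and in Theorem \ref{cube} is the identification of the continuation with $\Psi_m$ for $m\le0$. We do not obtain a closed formula for the differentials of \eqref{eqSS}, and we make no claim about Floer cohomology.
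\end{rem}

\begin{rem}
The page in (ii) cannot be bounded in terms of $d$ alone, despite the wording of \cite[Proposition 1.2]{BFLN}. Replacing $W$ by $cW$ turns $d_r$ into $d_{cr}$, and non-zero rational differentials do occur. For instance, take $f=x$ on $\bC^2$, $\Sigma=\{0\}$ and $m=1$, and blow up the origin and then a general point of the exceptional curve. The first page has rank $3$ and the abutment has rank $1$.
\end{rem}

\section{Proof of the main results}\label{secProof}

We let the zeros of $f(\gamma)$ move in the $t$-plane. This gives chain models for the $\Psi_m$ on which the fusion operators commute strictly. The associated graded objects are sheaves on $Y$, where the theorems can be checked locally.

Write $\ii=\sqrt{-1}$ and fix an integer $l\ge2\max\nu_i+\max w_i$. A \emph{domain} will be a connected, simply connected open set $U\subset\bC$ containing $0$. For $m\ge0$ and $k\in\{0,1,2\}$, let $B$ be the manifold of pairs $(D,s)$, where $D\in\Sym^mU$ is an effective divisor and $s=(s_r)_{1\le r\le k}$ is a tuple of marked points of $U$, with $s_1=0$ if $k\geq 1$. Put
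$$
P_D(t)=\prod_{\tau\in D}(\tau-t),\qquad \hat D=lD+\sum_r[s_r],
$$
and regard divisors as finite subschemes of $\bC$. Define
$$
Z=Z^{(k)}_m(U)=\left\{(D,s,\gamma,z)\ \left|\ \begin{array}{l}\gamma:\hat D\to X,\quad f(\gamma)=P_D\,u\text{ with $u$ a unit on }\hat D-D,\\ z\in\bC^k,\quad e^{z_r}=u(s_r)\text{ for all } r\end{array}\right.\right\}.
$$
In charts of $X$, a map $\hat D\to X$ is a $d$-tuple of polynomials modulo the equation of $\hat D$. These maps form a manifold submersive over $B$, and $Z$ is a covering space of a locally closed analytic subset of it. We give $Z$ the reduced structure. Let $\beta:Z\to B$ be the projection, and let $\epsilon=(\gamma(s_r))_r:Z\to X^k$. The \emph{central fiber} $Z_o$ is the fiber over the point $o\in B$ where $D=m[0]$ and all $s_r=0$. Unless stated otherwise $k=1$, and then $T$ acts by $z\mapsto z+2\pi\ii$.

Given a point of $Z$, extend $\gamma$ to a holomorphic map on a small neighborhood of $\hat D$, and lift this to a map $\tilde\gamma$ into $Y$. Put $D_i=\tilde\gamma^*E_i$, so that $D=\sum N_iD_i$. For $\lambda\in\bN^S$ with $N(\lambda)=m$, let $Z^\lambda\subset Z$ be the locus where $\deg D_i=\lambda_i$ for all $i$. Set
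$$
F^pZ=\bigcup_{w(\lambda)\ge p}Z^\lambda.
$$
Let $B^\lambda$ be the manifold of tuples $((D_i),s)$ with $D_i\in\Sym^{\lambda_i}U$. Let $\tilde Z^\lambda$ be the space of tuples $((D_i),s,\eta,z)$, where $\eta:\hat D\to Y$ satisfies $\eta^*E_i=D_i$ for all $i$, and $z$ is as above for $\gamma=h\eta$.

We call a smooth holomorphic map $\rho:A'\to A$ an \emph{affine submersion} if all its fibers are isomorphic to $\bC^e$. The trace $R\rho_!\Lambda[2e]\to\Lambda$ is then an isomorphism on stalks. Hence so is the pull-back $\omega_A[2e]\to R\rho_*\omega_{A'}$, which is its dual. The following lemma is proved in the Appendix.

\begin{lemma}\label{lemStrata}
{\rm (a)} Let $m_\tau$ be the multiplicity of $\tau\in\hat D$ in $D$. Then $\tilde\gamma$ modulo $(t-\tau)^{m_\tau+1}$ depends only on the point of $Z$. Hence so do the $D_i$ and $\tilde\epsilon=(\tilde\gamma(s_r))_r\in Y^k$.

{\rm (b)} $F^pZ$ is a closed analytic subset of $Z$. If $w(\lambda)=p$, then $Z^\lambda$ is open and closed in $F^pZ\setminus F^{p+1}Z$.

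{\rm (c)} $\tilde Z^\lambda$ and $Z^\lambda$ are manifolds, and $h$ induces an affine submersion $\rho:\tilde Z^\lambda\to Z^\lambda$. The map $\tilde\epsilon$ is holomorphic on $Z^\lambda$, and $Z^\lambda\to B^\lambda$ is a submersion of relative dimension $d(lm+k)-\nu(\lambda)$.
\end{lemma}

We use locally finite subanalytic chains with coefficients in $\Lambda$, see \cite{Ha} and \cite[\S9.2]{KS}. They form a complex of c-soft sheaves representing the dualizing complex. On the level of chains one has restriction to open sets, direct image under closed embeddings, exterior products, and pull-back along smooth holomorphic maps. A chain of real dimension $n$ in $Z$ is given the cohomological degree $2d(lm+k)-n$.

For a locally closed analytic subset $A\subset Z$, let $M(A)$ be the complex of those chains on $A$ whose support lies over a compact subset of $B$. Define complexes of sheaves by sheafifying:
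\begin{align*}
\cM^{(k)}_m(U)\ \text{on }X^k&:\quad V\mapsto M(\epsilon^{-1}V),\\
\cM^\lambda(U)\ \text{on }Y^k&:\quad V\mapsto M(Z^\lambda\cap\tilde\epsilon^{-1}V).
\end{align*}
We put $\cM_m=0$ for $m<0$ and $\cM^\lambda=0$ for $\lambda\notin\bN^S$. Let $\cC_m\subset\cM_m(U)$ and $\cC^\lambda\subset\cM^\lambda(U)$ be the subcomplexes of chains on the central fiber. They represent $R\epsilon_*\omega_{Z_o}$ and $R\tilde\epsilon_*\omega_{Z_o^\lambda}$, up to the shift. The subsets $F^pZ$ filter $\cC_m$ and $\cM_m(U)$. For $U\subset U'$, extension by zero gives $\cM_m(U)\to\cM_m(U')$, and similarly for $\cM^\lambda$.

\begin{lemma}\label{lemConc}
The inclusion $\cC_m\to\cM_m(U)$ is a filtered quasi-isomorphism, and $\cC^\lambda\to\cM^\lambda(U)$ is a quasi-isomorphism. Restriction of chains induces an isomorphism
\begin{equation}\label{eqGr}
\gr^p\cM_m(U)\xrightarrow{\ \sim\ }\bigoplus_{N(\lambda)=m,\ w(\lambda)=p}Rh_*\cM^\lambda(U).
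\end{equation}
The same holds for $k=2$, with $h\times h$ in place of $h$. For $k=2$ it also holds if $Z$ is replaced by $Z_\Delta=\{s_2=0\}$ or by $Z_\Delta^0=\{s_2=0,\ z_1=z_2\}$.
\end{lemma}

\begin{proof}
Let $A=F^pZ\cap\epsilon^{-1}V$ or $A=Z^\lambda\cap\tilde\epsilon^{-1}V$, with $V$ open. We show that the chains on the central fiber of $A$ map quasi-isomorphically to $M(A)$. This map represents
\begin{equation}\label{eqCon}
R\Gamma_{\{o\}}(B,R\beta_*\omega_A)\to R\Gamma_c(B,R\beta_*\omega_A).
\end{equation}

Stratify $B$ according to the coincidences among the points of $D$ and the marked points. Locally along a stratum, the schemes $\hat D$ are identified by translating each of their points. This preserves the condition on $f(\gamma)$, the vector $\lambda$, and the maps $\epsilon$ and $\tilde\epsilon$. It multiplies $u(s_r)$ by an invertible holomorphic function on the stratum, which locally has a logarithm. So $A$ is locally trivial over each stratum, and $R\beta_!\Lambda_A$ has locally constant cohomology on each stratum.

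A homeomorphism $(U,0)\cong(\bC,0)$ transports the scaling action of $\bR_{>0}$ to $U$, and hence to $B$. Each orbit lies in a stratum, so $R\beta_!\Lambda_A$ is conic. Its dual $R\beta_*\omega_A$ is then conic too \cite[\S3.7]{KS}. Moreover, $(B,o)$ is equivariantly homeomorphic to a vector space with its origin. For a conic complex on a vector space, $R\Gamma_{\{0\}}\to R\Gamma_c$ is an isomorphism \cite[Proposition 3.7.5]{KS}. Thus \eqref{eqCon} is an isomorphism.

This proves the first two claims. It also reduces \eqref{eqGr} to the central fiber, where it follows from the localization sequence of Borel--Moore homology and Lemma \ref{lemStrata}(b). For $Z_\Delta$ and $Z_\Delta^0$, use the base $\Sym^mU$ instead of $B$.
\end{proof}

\begin{lemma}\label{lemId}
For $m\ge0$ one has $\cC_m|_{X_0}\simeq\Psi_m$, compatibly with $T$. For $\lambda\in\bN^S\setminus\{0\}$ one has $\cC^\lambda\simeq R\varpi_*\Lambda_{G_\lambda}[-2\nu(\lambda)]$, and $\cC^0|_E\simeq\psi_{f\circ h}\Lambda$.
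\end{lemma}

\begin{proof}
For $m=0$, the space $Z=\{(x,z)\mid e^z=f(x)\}$ is the infinite cyclic cover of $X\setminus X_0=Y\setminus E$. The claims on $\cC_0$ and $\cC^0$ are then the definition of nearby cycles. For $m>0$, the map
$$
Z_o\to\sX_m\times\bC,\qquad(\gamma,z)\mapsto\big(\gamma(-e^{-z/m}t)\bmod t^{m+1},\ z\big)
$$
is an affine submersion of relative dimension $d(l-1)m$. It takes $T$ to the product of the rotation of $\sX_m$ and a translation of $\bC$. This identifies $\cC_m$.

Let $I=\supp\lambda$. For $\eta$ in $\tilde Z^\lambda_o$, the coefficients of $(-t)^{\lambda_i}$ in local equations of the $E_i$, $i\in I$, form a normal vector $v$ to $E_I^\circ$. The leading term of $f\circ h$ takes the value $e^z$ on $v$. Fix $i\in I$ and multiply the $i$-th component of $v$ by $e^{-z/N_i}$. This gives an affine submersion $\tilde Z^\lambda_o\to G_I\times\bC$ over $E_I^\circ$. Now apply Lemma \ref{lemStrata}(c).
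\end{proof}

We now construct the fusion operators. Let $C_b$ be the central fiber of $Z_b^{(0)}$, that is, the set of jets $\delta$ modulo $t^{lb}$ along which $f$ has order $b>0$. Let $U\subset U'$ be domains, and let $a\in U'\setminus U$ be a positive real number. Take the branch of $\log(a-t)$ on $U$ that is real at $0$. Insertion at $a$ is the map $Z_m^{(k)}(U)\times C_b\to Z_{m+b}^{(k)}(U')$ given by
$$
((D,s,\gamma,z),\delta)\mapsto\big(D+b[a],\ s,\ \gamma\sqcup\delta(t-a),\ (z_r-b\log(a-s_r))_r\big).
$$
It is a closed embedding over every compact subset of $B$. Let $\Theta\subset C_b$ be a closed subvariety of codimension $c$ in the jet scheme. The product with $\Theta$, followed by insertion, is a chain map $\cM_m^{(k)}(U)\to\cM_{m+b}^{(k)}(U')[2c]$. By Lemmas \ref{lemConc} and \ref{lemId}, for $k=1$ it defines
$$
[\Theta]:\Psi_m\to\Psi_{m+b}[2c].
$$

This morphism is represented by the composite $\cC_m\to\cM_{m+b}(\bC)[2c]$, so it does not depend on $U$ and $U'$. It does not depend on $a$, because moving $a$ in $\bR_{>0}$ gives a chain homotopy. Increasing $l$ replaces $Z$ by the source of an affine submersion onto $Z$, and the pull-back commutes with insertion if $\Theta$ is replaced by its preimage. So $[\Theta]$ is independent of $l$, and it is defined for subvarieties of jet schemes of any level $\geq b$. Insertions at distinct points commute strictly, since the cycles inserted have even dimension. They also commute with $T$.

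By Lemma \ref{lemStrata} for $k=0$, the variety $\Theta_i$ has codimension $\nu_i$ and lies in $F^{w_i}C_{N_i}$, and its part outside $F^{w_i+1}C_{N_i}$ is exactly the stratum $C^{e_i}$ with $\lambda=e_i$. Hence $\theta_i$, and the homotopy above, raise the filtration by $w_i$. Under \eqref{eqGr}, the map $\gr\theta_i$ is the direct image of the chain maps
$$
\theta_i:\cM^\lambda(U)\to\cM^{\lambda+e_i}(U')[2\nu_i]
$$
given by inserting $C^{e_i}$. We compute these on stalks.

Let $y\in E_J^\circ$. Choose a coordinate polydisc $V$ centered at $y$ that meets only the $E_j$ with $j\in J$, and on which $f\circ h=\prod_{j\in J}y_j^{N_j}$. Consider the commutative Lie group
$$
\bT=\Big\{(v,z)\in(\bC^*)^J\times\bC\ \Big|\ \prod v_j^{N_j}=e^z\Big\}.
$$
It has $\gcd(N_j\mid j\in J)$ components, each homotopy equivalent to $(S^1)^{|J|-1}$. The translation by $(1,2\pi\ii)$ permutes them transitively, because the quotient $(\bC^*)^J$ is connected. For $\lambda\in\bN^J$ and $1\le r\le k$ define
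$$
\kappa_r:Z^\lambda\cap\tilde\epsilon^{-1}(V^k)\to\bT,\qquad
\kappa_r=\bigg(\Big(\frac{y_j(\tilde\gamma)}{P_{D_j}}(s_r)\Big)_{j\in J},\ z_r\bigg).
$$
By Lemma \ref{lemStrata} this map is well defined and holomorphic.

The fiber of $Z^\lambda\cap\tilde\epsilon^{-1}(V^k)$ over a point of $B^\lambda$ is a cycle of degree $2\nu(\lambda)$ in $M(Z^\lambda\cap\tilde\epsilon^{-1}(V^k))$. Its class $\phi_\lambda$ does not depend on the point, since a path in $B^\lambda$ pulls back to a chain under a submersion. For $k=1$ and $\xi\in H^*(\bT)$ put
$$
\langle\xi\rangle_\lambda=\kappa_1^*\xi\cap\phi_\lambda.
$$

\begin{lemma}\label{lemLocal}
If $\lambda\notin\bN^J$, then $\cM^\lambda(U)$ is acyclic on $V^k$. If $\lambda\in\bN^J$ and $k=1$, then $\xi\mapsto\langle\xi\rangle_\lambda$ identifies the cohomology sheaves of $\cM^\lambda(U)$ along $E_J^\circ\cap V$ with the constant sheaf $H^{*-2\nu(\lambda)}(\bT)$. Moreover $\theta_j\langle\xi\rangle_\lambda=\langle\xi\rangle_{\lambda+e_j}$ for $j\in J$.
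\end{lemma}

\begin{proof}
By Lemma \ref{lemConc}, the cohomology can be computed on the central fiber. If $\lambda\notin\bN^J$, that fiber has no points over $V^k$. Suppose $\lambda\in\bN^J$. On the part of $\tilde Z_o^\lambda$ over $V$, the coordinate $v_j$ of $\kappa_1\rho$ ranges over $\bC^*$ if $\lambda_j>0$, and over a punctured disc if $\lambda_j=0$. The other coefficients of the jet range independently over discs or lines. Hence $\kappa_1\rho$ is a homotopy equivalence there. Since $\rho$ is an affine submersion, Poincar\'e duality shows that $\xi\mapsto\langle\xi\rangle_\lambda$ is an isomorphism over $V$. The same applies to smaller polydiscs centered at points of $E_J^\circ\cap V$, which gives the statement on stalks.

Inserting $C^{e_j}$ at $a$ identifies $Z_o^\lambda\times C^{e_j}$ with a fiber of $Z^{\lambda+e_j}\to B^{\lambda+e_j}$. It changes $\kappa_1$ by $v_j\mapsto v_j/a$ and $z\mapsto z-N_j\log a$. This is a translation by an element of the identity component of $\bT$, so it acts trivially on $H^*(\bT)$. The formula follows.
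\end{proof}

Next we arrange all the operators in one strictly commutative diagram. Choose distinct positive integers $a_{ij}$, for $i\in S$ and $j\ge1$. For $\alpha\in\bN^S$ define the slit domains
$$
U^+_\alpha=\bC\setminus\bigcup_{i\in S,\ j>\alpha_i}(a_{ij}+\ii\bR_{\ge0}),\qquad
U_\alpha=U_\alpha^+\setminus(-1+\ii\bR_{\ge0}).
$$
Fix $m\in\bZ$. For $\lambda\in\bZ^S$ with $N(\lambda)=m$ put
$$
\cP_\alpha=\cM_{m+N(\alpha)}(U_\alpha)[2\nu(\alpha)]\big|_{X_0},\qquad
\cP^\lambda_\alpha=\cM^{\lambda+\alpha}(U_\alpha)[2\nu(\alpha)]\big|_E.
$$
Let $\theta_i:\cP_\alpha\to\cP_{\alpha+e_i}$ be given by insertion at $a_{i,\alpha_i+1}$, and similarly for $\cP^\lambda$. These chain maps commute. Shift the filtration of $\cP_\alpha$ by $w(\alpha)$, so that they are filtered. For $n\ge1$ consider the truncated Koszul complex
$$
\cK_n=\operatorname{Tot}\Big(\bigoplus_{|L|=1}\cP_{ne_L}\to\bigoplus_{|L|=2}\cP_{ne_L}\to\cdots\to\cP_{ne_S}\Big),
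$$
with maps $\pm\theta_i^n$ and with the term $L$ in position $|L|-1$. There is an augmentation $\cP_0\to\cK_n$. There are also maps $\cK_n\to\cK_{n+1}$ compatible with it, given by $\prod_{i\in L}\theta_i$ on the term $L$. Define $\cK_n^\lambda$ from $\cP^\lambda$ in the same way. The filtration on $\cK_n$ is finite, and by \eqref{eqGr} and proper base change
\begin{equation}\label{eqGrK}
\gr^p\cK_n\simeq\bigoplus_{\lambda\in\bZ^S,\ N(\lambda)=m,\ w(\lambda)=p}Rh_*\cK_n^\lambda .
\end{equation}

\begin{lemma}\label{lemKos}
{\rm (a)} If $m\ge0$, then $\cP_0^\lambda\to\cK_n^\lambda$ is a quasi-isomorphism for all $\lambda$ and all $n\ge1$. Hence $\Psi_m\simeq\cP_0\to\cK_n$ is a filtered quasi-isomorphism.

{\rm (b)} Let $m<0$ and $n>-m$. The stalk of $\cK_n^\lambda$ at $y\in E_J^\circ$ is acyclic unless $-\lambda\in\bN^S$ and $\supp\lambda=J$. In that case all the terms with $L\ne J$ are acyclic near $y$. The map $\cK_n\to\cK_{n+1}$ is a quasi-isomorphism.
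\end{lemma}

\begin{proof}
Up to shifts, the cone of $\cP_0^\lambda\to\cK_n^\lambda$ is the total complex of the cube $L\mapsto\cM^{\lambda+ne_L}$. Take stalks at $y\in E_J^\circ$ and apply Lemma \ref{lemLocal}. If $\lambda_j\ge0$ for some $j\in J$, then all the edges in direction $j$ are quasi-isomorphisms. If $\lambda_i\notin\{0,-n\}$ for some $i\notin J$, then all the vertices are acyclic. So the cone is acyclic at $y$ unless
$$
\lambda_j<0\ \text{ for all }j\in J,\qquad \lambda_i\in\{0,-n\}\ \text{ for all }i\notin J.
$$
As $J\ne\emptyset$, these conditions force $m=N(\lambda)<0$. This proves (a).

In case (b) we have $\cP_0^\lambda=0$. The conditions above give $\lambda_i\ge m>-n$ for all $i$, so $\supp\lambda=J$. Then $\lambda+ne_L\in\bN^J$ only for $L=J$. On that term, $\prod_{j\in J}\theta_j$ is a quasi-isomorphism at $y$. Therefore every map $\cK_n^\lambda\to\cK_{n+1}^\lambda$ is a quasi-isomorphism, and we conclude by \eqref{eqGrK}.
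\end{proof}

\begin{theorem}\label{thmDual}
If $m<0$ and $n>-m$, then $\cK_n\simeq\Psi_m$.
\end{theorem}

\begin{proof}
Put $b=-m$. Since $\Psi_m\simeq\bD\Psi_b[2-2d]$, it is enough to construct a perfect pairing $\cK_n\otimes^L\cC_b\to\omega_{X_0}[2-2d]$. Let $\cK'_n$ and $\cK_n'^{\,\lambda}$ denote the complexes constructed as above for the integer $0$ in place of $m$.

\emph{Step 1: a product.} Take the branch of $\log(1+t)$ on $U_\alpha$ that vanishes at $0$. For $c>0$ we insert a marked jet at the point $-1$:
\begin{gather*}
Z_c^{(1)}(U_\alpha)\times\big(Z_b^{(1)}\big)_o\to Z^{(2)}_{c+b}(U_\alpha^+),\\
((D,\gamma,z),(\delta,z'))\mapsto\Big(D+b[-1],\ (0,-1),\ \gamma\sqcup\delta(t+1),\ \big(z-\pi\ii b,\ z'-\sum_{\tau\in D}\log(1+\tau)\big)\Big).
\end{gather*}
This commutes with the insertion at any $a=a_{ij}$, because both branches involved give the real value of $\log(1+a)$. It defines a chain map $\cM_c(U_\alpha)\boxtimes\cC_b\to\cM^{(2)}_{c+b}(U_\alpha^+)$ of degree $0$.

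The subset $Z_\Delta^0$ is open and closed in $Z_\Delta$. Forgetting the second marked point is an affine submersion $Z_\Delta^0\to Z^{(1)}$ of relative dimension $d$. Let $\cM_\Delta$ and $\cM_\Delta^0$ be the complexes of chains for these two spaces over $U_\alpha^+$, and let $\Delta$ be the diagonal of $X$. Inclusion, restriction and pull-back give chain maps
\begin{equation}\label{eqZig}
\cM^{(2)}_{c+b}(U_\alpha^+)\xleftarrow{\ \sim\ }\cM_\Delta\longrightarrow\cM_\Delta^0\xleftarrow{\ \sim\ }\Delta_*\cM_{c+b}(U_\alpha).
\end{equation}
The outer two are filtered quasi-isomorphisms by Lemma \ref{lemConc}. All these maps are filtered and commute with the $\theta_i$. They are also defined on the strata $Z^\lambda$, compatibly with \eqref{eqGr}. Forming Koszul complexes and restricting to the diagonal, we get a morphism in the filtered derived category of $X_0$, and morphisms on $E$,
$$
\cK_n\otimes^L\cC_b\to\cK'_n,\qquad \cK_n^\lambda\otimes^L\cC^\mu\to\cK_n'^{\,\lambda+\mu}.
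$$
The graded pieces of the first are induced by the second under $Rh_*$.

\emph{Step 2: the trace.} By Lemmas \ref{lemKos}(a) and \ref{lemId}, $\cK_n'^{\,\lambda}$ is acyclic for $\lambda\ne0$, and $\cK_n'^{\,0}\simeq\psi:=\psi_{f\circ h}\Lambda$. So $\cK_n'\simeq Rh_*\psi$, with filtration concentrated in level $0$. Let $\iota:E\to Y$ and $\jmath:Y\setminus E\to Y$ be the inclusions. The connecting morphisms of the triangles
$$
\iota^*R\jmath_*\Lambda\to\psi\xrightarrow{T-1}\psi,\qquad \iota^!\Lambda\to\Lambda_E\to\iota^*R\jmath_*\Lambda
$$
compose to a $T$-invariant morphism
$$
\operatorname{tr}:\psi\to\iota^*R\jmath_*\Lambda[1]\to\iota^!\Lambda[2]=\omega_E[2-2d].
$$
Together with $Rh_*\omega_E\to\omega_{X_0}$, it gives the required pairing. By adjunction we obtain a filtered morphism $\cK_n\to\bD\cC_b[2-2d]$, and it suffices to check that this is an isomorphism on graded pieces.

The summands $Rh_*\cK_n^\lambda$ and $Rh_*\cC^\mu$ pair to zero unless $\lambda=-\mu$. The complex $\cK_n^\lambda$ is acyclic unless $-\lambda\in\bN^S$. As $h$ is proper, we are reduced to showing that
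\begin{equation}\label{eqLocDual}
\cK_n^{-\mu}\to\bD\cC^\mu[2-2d]
\end{equation}
is an isomorphism on $E$, for each $\mu\in\bN^S$ with $N(\mu)=b$. Let $J=\supp\mu$. The target is a shift of $R\varpi_!\Lambda_{G_J}$, so it has zero stalks outside $E_J^\circ$. So does the source, by Lemma \ref{lemKos}(b).

\emph{Step 3: the local pairing.} Let $y\in E_J^\circ$, with $V$ and $\bT$ as in Lemma \ref{lemLocal}. Over $V$, the terms with $L\not\subset J$ form acyclic subcomplexes of our Koszul complexes, and we divide by them. The term $L=J$ then becomes a subcomplex, and it is all that remains of $\cK_n^{-\mu}$. Hence the pairing factors as
$$
\cM^{ne_J-\mu}[\sigma]\otimes^L\cC^\mu\to\cM^{ne_J}[\sigma]\xrightarrow{\ g\ }\cK_n'^{\,0}\simeq\psi\xrightarrow{\ \operatorname{tr}\ }\omega_E[2-2d],
$$
where $\sigma=2n\nu_J+1-|J|$. On $V$, the cohomology sheaves of $\cM^{ne_J-\mu}$, $\cC^\mu$ and $\cM^{ne_J}$ are supported on $E_J^\circ$. They are constant there, with stalk the free module $H^*(\bT)$. So $\operatorname{tr}\circ g$ factors through $\omega_{E_J^\circ}[2-2d]=\Lambda[2-2|J|]$. On stalks it is a $T$-invariant linear form
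$$
\ell:H^{|J|-1}(\bT)\to\Lambda.
$$
The morphism \eqref{eqLocDual} is an isomorphism at $y$ if the induced pairing on $H^*(\bT)$ is perfect.

We first compute the product. The insertion of Step 1 identifies the product of the central fibers of $Z^{ne_J-\mu}$ and $Z^\mu$ with a fiber of $Z^{ne_J}\to B^{ne_J}$, for $k=2$. On this fiber $\kappa_2$ is the map $\kappa_1$ of the second factor. The map $\kappa_1$ is that of the first factor, translated by $((e^{-\pi\ii\mu_j})_j,-\pi\ii b)$, which lies in the identity component of $\bT$. So the product of $\langle\xi\rangle$ and $\langle\xi'\rangle$ is $(\kappa_1^*\xi\cup\kappa_2^*\xi')\cap\phi_{ne_J}$, up to a sign depending on the degrees. Now represent $\phi_{ne_J}$ by the central fiber and apply \eqref{eqZig}. Since $\kappa_1=\kappa_2$ on $Z_\Delta^0$, the result is $\pm\langle\xi\cup\xi'\rangle$. Thus the pairing is $\pm\ell(\xi\cup\xi')$.

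Next we show that $\ell$ is surjective. It is the map induced by $\operatorname{tr}\circ g$ on $H^{2d-2}_{\{y\}}$. For $\emptyset\ne L\subsetneq J$, the complex $\cM^{ne_L}$ is a shift of $R\varpi_*\Lambda_{G_L}$. Its costalk at $y$ vanishes, because $y\notin\varpi(G_L)$. Hence $g$ is an isomorphism on costalks at $y$, and in particular $H^{2d-1}_{\{y\}}(\psi)=0$. Also $H^{2d}_{\{y\}}(\Lambda_E)=0$, since $E$ has real dimension $2d-2$. The two triangles of Step 2 now show that $\operatorname{tr}$ is surjective on $H^{2d-2}_{\{y\}}$.

Orient the tori onto which the components of $\bT$ retract, invariantly under translations. This gives a basis of $H^{|J|-1}(\bT)$, which $T$ permutes transitively. So $\ell$ takes the same value on all basis elements, and this value is a unit by surjectivity. The pairing is therefore a unit multiple of the Poincar\'e pairing on a disjoint union of compact tori, and it is perfect.
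\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) The filtration and its graded pieces are given by Lemmas \ref{lemConc} and \ref{lemId}. Dually, $R\pi_{0!}\Lambda_{\sX_m}$ is filtered with graded pieces the sums of the complexes $R(h\varpi)_!\Lambda_{G_\lambda}[-2(dm-\nu(\lambda))]$. Applying $H_c^*(\Sigma,-)$ gives \eqref{eqSS}.

(ii) Up to their shifts, the $\theta_i$ are commuting morphisms in the filtered derived category. So they act on the spectral sequence, whose first page is
$$
\bigoplus_{m>0}E_1(m)=\bigoplus_{\lambda\in\bN^S\setminus\{0\}}\bH^*(Rh_*\cC^\lambda).
$$
Each summand is a finitely generated $\Lambda$-module, by algebraic constructibility. By Lemma \ref{lemLocal}, $\theta_i:\cC^\lambda\to\cC^{\lambda+e_i}[2\nu_i]$ is an isomorphism whenever $\lambda_i>0$. Hence the first page is generated over $\Lambda[\theta]$ by the summands $\lambda=e_I$ with $E_I^\circ\neq\emptyset$.

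As $\Lambda[\theta]$ is Noetherian, all the pages are finitely generated. So is $\HH$, since its filtration is finite for each $m$. The ascending chain of submodules of boundaries in the first page stabilizes, which gives the uniform degeneration. Finally, if the differentials vanish on the generators, then they all vanish, by induction on $r$.

(iii) The algebra $R$ is a submodule of $\operatorname{End}_{\Lambda[\theta]}(\HH)$, so it is finite over $\Lambda[\theta]$. Therefore $\PP$ is projective, the sheaves $\widetilde{\HH(m)}$ are coherent, and the affine open sets $\{\theta_i\ne0\}$ cover $\PP$.

Compute $\bH^*$ by applying a functorial flabby resolution to each $\cP_\alpha$. This gives a direct system, indexed by $n$, of complexes of $\Lambda$-modules computing $\bH^*(\cK_n)$. By Lemma \ref{lemKos} and Theorem \ref{thmDual}, its direct limit has cohomology $\bH^*(\Psi_m)$. The finite filtration by $|L|$ gives a spectral sequence with
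$$
E_1^{p,q}=\bigoplus_{|L|=p+1}\varinjlim_n\bH^{q+2n\nu_L}(\Psi_{m+nN_L})
=\bigoplus_{|L|=p+1}\HH\big[\theta_i^{-1}\mid i\in L\big]^q_m .
$$
This is the \v Cech complex of $\widetilde{\HH(m)}$ for the above cover, so $E_2$ is as stated. For $m\ge0$, all the maps used commute with $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cube}]
For $\alpha\in\bN^S$, let $\cQ_\alpha$ be the complex $\varinjlim_n\cK_n$ formed from the translated diagram $\alpha'\mapsto\cP_{\alpha+\alpha'}$. Up to the shift $[2\nu(\alpha)]$, that diagram is the one attached to $m+N(\alpha)$ and to the points $a_{i,\alpha_i+j}$. By Lemma \ref{lemKos} and Theorem \ref{thmDual},
$$
\cQ_\alpha\simeq\Psi_{m+N(\alpha)}[2\nu(\alpha)].
$$
The $\theta_i$ make $L\mapsto\cQ_{e_L}$ a commutative cube. For $m\geq 0$ it is quasi-isomorphic to the cube $L\mapsto\cP_{e_L}$.

The complexes $\cQ_\alpha$ have compatible finite filtrations whose graded pieces are sums of shifts of $\varinjlim_n\cP_{\alpha+ne_I}$, with $I\neq\emptyset$. For $i\in I$, the map $\theta_i$ is an isomorphism between these direct limits, by cofinality. So the total complex of the cube is acyclic.

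Now take $m=-N_S$ and replace each $L$ by its complement. Acyclicity says that $\Psi_0$ is quasi-isomorphic to a total complex with the terms $\Psi_{-N_L}[-2\nu_L]$, $L\ne\emptyset$, in positions $1-|L|$. Applying $H_c^*(\Sigma,-)$ gives \eqref{eqMil}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{jordan}]
Take $\Lambda=\bC$ and $\bH^*=H^*_{\{x\}}(X_0,-)$. Then $\bH^*(\Psi_0)$ is dual to $H^*(F_x)$, and $\HH_m$ is dual to $H_c^*(\sX_m(f,x))$. On all these spaces $T$ is defined over $\mathbb Q$ and its eigenvalues are roots of unity. So its Jordan form is unchanged by duality or inversion.

On each $\HH_m$ the operator $T$ has finite order. Hence $G=\bigoplus_{j>0}(\HH_{jn_0})_\zeta$ is a direct summand of $\HH$ as a module over the polynomial ring in the elements $\theta_i^{n_0/N_i}$. By Theorem \ref{main}(ii) it is finitely generated, so it defines a coherent sheaf $\widetilde G$ on $\mathbb P^{|S|-1}$. Let $e$ be the dimension of its support, with $e=-1$ if $\widetilde G=0$.

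Consider the spectral sequence of Theorem \ref{main}(iii) for $m=0$. The operator $T$ is semisimple on its first page, and the $\zeta$-eigenspace of that page is the standard \v Cech complex of $\widetilde G$. Thus the $\zeta$-part of $E_2^{p,*}$ vanishes unless $0\le p\le e$. It follows that $(T-\zeta)^{e+1}$ kills the generalized $\zeta$-eigenspace of the abutment, so $e\ge k-1$. For large $j$, the dimension of $G_j$ is a polynomial in $j$ of degree $e$, with leading coefficient at least $1/e!$. The inequality follows.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{lemStrata}. For a fixed divisor $D=m[0]$ and an $m$-separating resolution, statements of this kind are proved in \cite{BFLN}, by means of wedges and a factorization of $h$ into blowups. We need them as $D$ moves, and we obtain them by constructing local sections of $\rho$.

We use the following form of the change of variables lemma, see \cite[Lemma 3.4]{DL99} and \cite[Theorem 1.6]{ELM}. \emph{Let $\eta$ be a jet on $Y$ modulo $t^n$, with order $e$ along $K_{Y/X}$, and assume $n>2e$. Then the jets modulo $t^n$ with the same image in $X$ as $\eta$ form an affine space of dimension $e$, and they all agree with $\eta$ modulo $t^{n-e}$.}

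\begin{proof}[Proof of Lemma \ref{lemStrata}]
At a point $\tau$, let $n$ be the multiplicity of $\hat D$ and let $e$ be the order of $\tilde\gamma$ along $K_{Y/X}$. Then $n\ge\max(1,lm_\tau)$ and $e\le(\max\nu_i-1)m_\tau$. So $n>2e$ and $n-e\ge m_\tau+1$. The quoted result gives (a). It also shows that the fibers of $\rho:\tilde Z^\lambda\to Z^\lambda$ are affine spaces of dimension $\sum(\nu_i-1)\lambda_i$.

Near a point of $\tilde Z^\lambda$, choose coordinates on $Y$ at each $\eta(\tau)$ that include equations $y_i$ of the $E_i$ through that point. The condition $\eta^*E_i=D_i$ reads $y_i(\eta)=P_{D_i}v_i$, with $v_i$ an arbitrary unit on the part of $\hat D-D_i$ near $\tau$. Hence $\tilde Z^\lambda$ is a manifold, submersive over $B^\lambda$ of relative dimension $d(lm+k)-\sum\lambda_i$.

Let $\cI=h_*\cO_Y(W)\subset\cO_X$. Since $W$ is $h$-very ample, $\cI\cO_Y=\cO_Y(W)$ and $Y$ is the blowup of $\cI$. As $l\ge\max w_i$, the quotient of $\cO_{\hat D}$ by the inverse image of $\cI$ has length $w(\lambda)$ at each point of $Z^\lambda$. This length is the fiber dimension of a coherent sheaf on $Z$. So $F^pZ$ is a closed analytic subset.

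Now fix $\tilde q_0\in\tilde Z^\lambda$, and put $q_0=\rho(\tilde q_0)$ and $p=w(\lambda)$. Let $O$ be a small neighborhood of $q_0$ in the reduced space $F^pZ\setminus F^{p+1}Z$. We claim that $O\subset Z^\lambda$, and that $\rho$ has a holomorphic section over $O$ passing through $\tilde q_0$.

Extend the jet of $\tilde q_0$ to a holomorphic map $\eta_0$ into $Y$, defined near the closure of a union $\Omega$ of small disjoint discs around the points of $\hat D$. We may assume that $\gamma_0=h\eta_0$ maps each closed disc into a chart of $X$, and that $f(\gamma_0)$ has no zeros outside $D$. For $q\in O$, Weierstrass division gives on each disc a unique vector polynomial $r_q$, of degree less than that of $\hat D(q)$ in the disc, such that $\gamma_q=\gamma_0+r_q$ restricts to the jet of $q$. It depends holomorphically on $q$, and $r_{q_0}=0$. After shrinking $O$ we obtain a holomorphic map
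$$
\Gamma:O\times\Omega\to X,\qquad (q,t)\mapsto\gamma_q(t).
$$
By Rouch\'e's theorem, the divisor of $f(\gamma_q)$ on $\Omega$ is exactly $D(q)$.

Let $A\subset O\times\Omega$ be the subspace defined by the inverse image of $\cI$. It is supported in the family of the divisors $D(q)$, so it is finite over $O$. All its fibers have length $p$. Since $O$ is reduced, the direct image of $\cO_A$ is locally free of rank $p$. Let $\chi(t)$ be the characteristic polynomial of multiplication by $t$ on it. Then $\cO_O[t]/(\chi)\to\cO_A$ is a surjection of locally free modules of the same rank, hence an isomorphism. So the inverse image of $\cI$ is generated by the monic polynomial $\chi$, and it is invertible.

By the universal property of the blowup, $\Gamma$ lifts to a holomorphic map $\tilde\Gamma:O\times\Omega\to Y$, and $\tilde\Gamma(q_0,-)=\eta_0$. The divisors $\tilde\Gamma(q,-)^*E_i$ stay in a compact subset of $\Omega$. Hence, for $q$ near $q_0$, they have degree $\lambda_i$ and vary holomorphically. Thus $O\subset Z^\lambda$, and restricting $\tilde\Gamma(q,-)$ to $\hat D(q)$ gives the section. This proves the claim.

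The claim shows that each $Z^\lambda$ with $w(\lambda)=p$ is open in $F^pZ\setminus F^{p+1}Z$. These sets form a partition, so they are also closed, which proves (b). The germ of $Z^\lambda$ at $q_0$ is a holomorphic retract of a smooth germ. It inherits the infinitesimal lifting property, and so it is smooth. Since a local section passes through every point of $\tilde Z^\lambda$, the map $\rho$ is a submersion. The remaining assertions of (c) descend from $\tilde Z^\lambda$ along $\rho$.
\end{proof}

\end{document}
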